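# Non-Quantized Mass Concentration for the $L^2$-Critical Nonlinear Schrödinger Equation in the Plane

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the mass absorbed by a singularity of $iu_t+\Delta u+|u|^2u=0$ in $L^2(\mathbb R^2)$ is not quantized. For every small $m>0$, we construct a solution which blows up in finite time at one point and concentrates there exactly the mass $\|Q\|_{L^2}^2+m$, where $Q$ is the ground state. Thus the quantization theorem of Merle and Raphaël does not extend from $H^1$ to the critical space. The extra mass is a wave trapped by the time-averaged potential of a much smaller soliton, which is driven back and forth by radiation of arbitrarily small mass. The same construction shows that soliton resolution fails in $L^2(\mathbb R^2)$.

## 1. Introduction and main results

We consider the equation
$$iu_t+\Delta u+|u|^2u=0,\qquad x\in\mathbb R^2.\tag{1.1}$$
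Each $u_0\in L^2(\mathbb R^2)$ generates a unique maximal solution in $C_tL^2_x\cap L^4_{t,\rm loc}L^4_x$, whose mass $\|u(t)\|_{L^2}^2$ is constant (Cazenave and Weissler [8]). Let $Q$ be the positive radial solution of $\Delta Q-Q+Q^3=0$ and set $M=\|Q\|_{L^2}^2$. Solutions of mass less than $M$ are global (Dodson [10]). This is sharp, because (1.1) is invariant under
$$u\longmapsto |t|^{-1}e^{i|x|^2/4t}\,\overline u(1/t,x/t),\tag{1.2}$$
which turns $e^{it}Q$ into a solution blowing up at $t=0$.

Blow-up forces the mass to concentrate. For radial $H^1$ data this goes back to Merle and Tsutsumi [22]. For $L^2$ data it was proved by Bourgain [5], refined by Merle and Vega [23] and Keraani [15], and extended to all dimensions by Bégout and Vargas [4]. In particular, by [15] and [10], if the mass is less than $2M$, if $T_{\max}<\infty$ and if $R(t)(T_{\max}-t)^{-1/2}\to\infty$, then
$$\liminf_{t\nearrow T_{\max}}\ \sup_{c\in\mathbb R^2}\int_{B(c,R(t))}|u(t,x)|^2dx\ge M.$$

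These lower bounds do not say which values the concentrated mass can take. The expected answer, known as quantization, is that it is a sum of masses of solitary waves (see Bourgain [6] and Merle and Raphaël [21]). This holds for the solutions of Merle [19], Bourgain and Wang [7], and Martel and Raphaël [17], and for the rough solutions of Colliander and Raphaël [9]. Merle and Raphaël [21] proved it for every $H^1$ blow-up solution with mass close to $M$: there are $x_0\in\mathbb R^2$ and $u^*\in L^2$ such that
$$|u(t)|^2\rightharpoonup M\delta_{x=x_0}+|u^*|^2\quad\text{as }t\nearrow T_{\max}.\tag{1.3}$$
Recently, Kwak and Kwon [16], for radial solutions, and Zhang [27], for all $H^1$ solutions, showed that the singular part of the limit consists of finitely many atoms of mass at least $M$. Their results do not determine these masses.

We prove that quantization is false in the setting of [5], even for masses arbitrarily close to $M$. The mechanism is as follows. A soliton of size $\lambda$ moving much faster than $1/\lambda$ acts on a long wave as the potential $2\lambda^{-2}Q^2(\cdot/\lambda)$. In dimension two, the integral of this potential is $2M$ for every $\lambda$. If the soliton runs rapidly back and forth along a segment, the wave sees the average potential, which has a bound state. The soliton is steered by small pulses of radiation. Their total mass can be made arbitrarily small, because the soliton is shrunk before each turn. Finally, (1.2) collapses the whole picture to a point.

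Trapping by time-averaged potentials is a laboratory technique [14], and the use of fast oscillations to act on low modes is familiar in control theory [2]. We use two substantial known results, both stated in Section 2: a decay estimate of Erdoğan and Green [11], and the spectral property of Merle and Raphaël [20]. The latter was established in dimension two, with numerical assistance, by Fibich, Merle and Raphaël [12]. It is also the basis of (1.3).

The paper is organized as follows. The main results are stated at the end of this section. Section 2 contains linear estimates along the path of the soliton and the averaging result. In Section 3 we study the averaged equation and the pulses. The theorems are proved in Section 4, and Section 5 gives some consequences.

We write $(f,g)=\operatorname{Re}\int f\overline g$, $\langle y\rangle=(1+|y|^2)^{1/2}$ and $e_1=(1,0)$. Constants are absolute unless a dependence is indicated. A *free wave* is a function $e^{it\Delta}f$ with $f\in L^2$. The kernel of $e^{it\Delta}$ is $K_t(x)=(4\pi it)^{-1}e^{i|x|^2/4t}$, and
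$$\mathcal D_IF(t)=-i\int_{I\cap(-\infty,t)}e^{i(t-t')\Delta}F(t')\,dt'.$$
We set $\Sigma=[0,1]\times\{0\}$ and denote by $V$ the arc length measure on $\Sigma$ multiplied by $2M$.

We recall Strichartz's estimates in the form we need. On a time interval $I$, let
$$S=L^\infty L^2\cap L^4L^4\cap L^4L^2(\Sigma),\qquad S'=L^1L^2+L^{4/3}L^{4/3}+L^{4/3}L^2(\Sigma).$$
Free waves belong to $S$, the trace bound being the one-dimensional $L^4L^\infty$ estimate. Let $\|f\|_{BV^p}$ be $\|f\|_{L^\infty L^2}$ plus the $p$-variation of $t\mapsto e^{-it\Delta}f(t)$ in $L^2$. If $p<q$, a right-continuous $f$ is an $\ell^1$ combination, of norm $\lesssim\|f\|_{BV^p}$, of *atoms* $\sum_l1_{I_l}e^{it\Delta}f_l$, where the intervals $I_l$ are disjoint and $\sum\|f_l\|_{L^2}^q\le1$ (see [13]). From this and duality,
$$\|f\|_S\lesssim\|f\|_{BV^3},\qquad\|f\|_{BV^{4/3}}\lesssim\|f(t_0)\|_{L^2}+\|(i\partial_t+\Delta)f\|_{S'}.\tag{1.4}$$
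Since $\|Vf\|_{S'}\lesssim|I|^{1/2}\|f\|_S$, the second estimate also holds with $\Delta+V$ in place of $\Delta$ when $|I|\le1$.

Our main results are the following.

**Theorem 1.1.** *There exists $m_0>0$ with the following property. For every $m\in(0,m_0]$ and every $\eta>0$, there are a solution $u$ of (1.1) with $u(0)\in L^2(\mathbb R^2)$ and $T_{\max}<\infty$, and a function $u^*$ with $\|u^*\|_{L^2}\le\eta$, such that, as $t\nearrow T_{\max}$,*
$$|u(t)|^2\rightharpoonup(M+m)\,\delta_{x=0}+|u^*|^2.$$
*More precisely, with $B_t=B(0,(T_{\max}-t)^{1/2})$,*
$$\int_{B_t}|u(t,x)|^2dx\longrightarrow M+m,\qquad\int_{\mathbb R^2\setminus B_t}|u(t,x)-u^*(x)|^2dx\longrightarrow0.$$

The total mass of this solution is at most $M+m+\eta^2$. Theorem 1.1 follows by (1.2) from the next result.

**Theorem 1.2.** *Let $m\in(0,m_0]$ and $\eta>0$. There are $\omega>0$ and a real $\varphi\in H^1(\mathbb R^2)$ with*
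$$\Delta\varphi+V\varphi+\varphi^3=\omega\varphi,\qquad\|\varphi\|_{L^2}^2=m,\tag{1.5}$$
*a solution $u$ of (1.1) on $(-\infty,-1]$, a function $u_-$ with $\|u_-\|_{L^2}\le\eta$, and parameters $\lambda(t)\to0$, $p(t)\in[0,1]$, $\gamma(t)\in\mathbb R$, such that*
$$\Big\|u(t)-\frac{e^{i(\gamma(t)+\dot p(t)x_1/2)}}{\lambda(t)}Q\Big(\frac{x-p(t)e_1}{\lambda(t)}\Big)-e^{i\omega t}\varphi-e^{it\Delta}u_-\Big\|_{L^2}\xrightarrow[t\to-\infty]{}0.$$

The potential $V$ does not appear in (1.1). It is created by the soliton, and $e^{i\omega t}\varphi$ is not a solution of (1.1).

## 2. Linear estimates along a moving soliton

### The linearized operator

Let $\Lambda=1+y\cdot\nabla$ and $\chi=\langle y\rangle^{-20}$. Let $\rho$ be the decaying radial solution of $(-\Delta+1-3Q^2)\rho=|y|^2Q/4$. Then $(Q,\rho)>0$. Set
$$\mathcal L\varepsilon=i(\Delta\varepsilon-\varepsilon+2Q^2\varepsilon+Q^2\overline\varepsilon).$$
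By Weinstein [26], the generalized kernel $\mathcal N$ of $\mathcal L$ is the real span of $iQ,\Lambda Q,i|y|^2Q,\rho,\nabla Q,iyQ$. Let $\Pi$ be the projection onto $\mathcal N$ whose kernel is $(i\mathcal N)^\perp$. It commutes with $\mathcal L$, and $e^{s\mathcal L}(1-\Pi)$ is uniformly bounded on $H^1$. If $\varepsilon_s=\mathcal L\varepsilon$, then
$$\begin{gathered}(\varepsilon,Q)_s=0,\quad(\varepsilon,i\Lambda Q)_s=2(\varepsilon,Q),\quad(\varepsilon,|y|^2Q)_s=-4(\varepsilon,i\Lambda Q),\\(\varepsilon,i\rho)_s=-\tfrac14(\varepsilon,|y|^2Q),\quad(\varepsilon,i\nabla Q)_s=0,\quad(\varepsilon,yQ)_s=-2(\varepsilon,i\nabla Q).\end{gathered}\tag{2.1}$$

The *spectral property* [20, 12] states that if $\varepsilon\in H^1$ is orthogonal to $Q,\Lambda Q,yQ,i\Lambda Q,i\Lambda^2Q,i\nabla Q$, then
$$H(\varepsilon):=\int|\nabla\varepsilon|^2+\int Q\,y\cdot\nabla Q\,\big(3(\operatorname{Re}\varepsilon)^2+(\operatorname{Im}\varepsilon)^2\big)\gtrsim\int|\nabla\varepsilon|^2+|\varepsilon|^2e^{-2|y|}.\tag{2.2}$$

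On the vector $\vec\varepsilon=(\varepsilon,\overline\varepsilon)$, $\mathcal L$ acts as $-i\mathcal H$, where
$$\mathcal H=\sigma_3(1-\Delta)+\mathcal W,\qquad\sigma_3=\begin{pmatrix}1&0\\0&-1\end{pmatrix},\qquad\mathcal W=Q^2\begin{pmatrix}-2&-1\\1&2\end{pmatrix}.$$
Erdoğan and Green ([11], Theorem 1.1 and Section 4) prove the following. If $\mathcal H$ has no embedded eigenvalue and $\mathcal H\psi=\pm\psi$ has no nonzero bounded solution, then for $|s|>2$ and $w=\log^2(2+|y|)$,
$$\|w^{-1}e^{is\mathcal H}P_{ac}f\|_{L^\infty}\lesssim|s|^{-1}(\log|s|)^{-2}\|wf\|_{L^1},$$
where $1-P_{ac}$ is the Riesz projection on the discrete spectrum.

**Lemma 2.1.**

1. *$\int_{\mathbb R}\|\chi e^{s\mathcal L}(1-\Pi)\chi\|_{L^2\to L^2}\,ds<\infty$.*
2. *There is a bounded symmetric real bilinear form $N(\varepsilon,\varepsilon')=(\varepsilon,\varepsilon')-(B\varepsilon,\varepsilon')$ on $L^2$ such that $N(\varepsilon,\mathcal L\varepsilon)=0$, $N(\varepsilon,iQ)=0$ and, for every $l$,*
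$$\|\langle y\rangle^lB\varepsilon\|_{H^1}\le C_l\|\langle y\rangle^{-l}\varepsilon\|_{H^{-1/2}}.$$

**Proof.** For 1, we use a virial argument, in the spirit of [20] and [18]. Non-real eigenvalues are excluded by the $H^1$ bound. A nonzero real eigenvalue, or a bounded solution at $\pm1$, gives a nonzero time-periodic solution of $\varepsilon_s=\mathcal L\varepsilon$ with mean zero, such that $\varepsilon\in L^\infty$ and $\nabla\varepsilon\in L^2$. Indeed, at $\pm1$ one component decays exponentially. The other is bounded with exponentially decaying Laplacian, so its gradient is $O(|y|^{-2})$.

By (2.1), $\Pi\varepsilon=0$. Choose real periodic functions $c_1,c_2$ such that $\tilde\varepsilon=\varepsilon+c_1\Lambda Q+ic_2Q$ is orthogonal to $\Lambda Q$ and $i\Lambda^2Q$. This is possible since $(Q,\Lambda^2Q)=-\|\Lambda Q\|_{L^2}^2$. Then $\tilde\varepsilon$ satisfies all the orthogonality conditions of (2.2), and $\tilde\varepsilon_s=\mathcal L\tilde\varepsilon+F$ with $F\in\operatorname{span}(\Lambda Q,iQ)$.

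Let $\vartheta$ be a cutoff equal to $1$ near $0$. As $R\to\infty$, the derivative of $\operatorname{Im}\int\vartheta(y/R)\,\overline{\tilde\varepsilon}\,y\cdot\nabla\tilde\varepsilon$ tends to
$$2H(\tilde\varepsilon)+2\operatorname{Im}\int\overline{\tilde\varepsilon}\,\Lambda F=2H(\tilde\varepsilon).$$
Here the term with three derivatives on the weight is $O(\|\nabla\tilde\varepsilon\|_{L^2(|y|\gtrsim R)})$, after one integration by parts. So $H(\tilde\varepsilon)$ has mean zero. By logarithmic cutoffs, (2.2) applies to $\tilde\varepsilon$. Hence $\tilde\varepsilon=0$ and $\varepsilon=\Pi\varepsilon=0$, a contradiction. Now 1 follows from [11].

For 2, let $\mathcal R(z)=(\mathcal H-z)^{-1}$ and
$$\Pi_+=\frac12+\frac1{2\pi}\,\mathrm{p.v.}\!\int_{\mathbb R}\mathcal R(\tfrac12+i\xi)\,d\xi,\qquad N(\varepsilon,\varepsilon')=(\sigma_3\Pi_+\vec\varepsilon,\vec\varepsilon\,').$$
The operator $\Pi_+$ commutes with $\mathcal H$ and vanishes on its kernel, and $\sigma_3\Pi_+$ and $\sigma_3\mathcal H\Pi_+$ are symmetric. This gives the algebraic properties.

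With the free resolvent $\mathcal R_0$ in place of $\mathcal R$, the same formula gives $(\varepsilon,\varepsilon')$. We have
$$\mathcal R-\mathcal R_0=-\mathcal R_0(\mathcal W-\mathcal W\mathcal R\mathcal W)\mathcal R_0.$$
With any polynomial weight, $\mathcal R_0(\frac12+i\xi)$ has norm $O(\langle\xi\rangle^{-3/4})$ from $H^{-1/2}$ to $L^2$, and $O(\langle\xi\rangle^{-1/2})$ from $L^2$ to $H^1$. The product is integrable in $\xi$. ∎

For $\theta\in\mathbb R$, define the localized operator
$$P_\theta\varepsilon=2Q^2\varepsilon+e^{2i\theta}Q^2\overline\varepsilon+ie^{i\theta}(\mathcal L+1)\Pi(e^{-i\theta}\varepsilon).$$
The last term damps the generalized kernel, since $i(\Delta-1+P_0)=\mathcal L(1-\Pi)-\Pi$. By Lemma 2.1, if $(i\partial_s+\Delta-1+P_\theta)\varepsilon=F$ with zero initial data, then, forward in time,
$$\|\chi\varepsilon\|_{L^2L^2}\lesssim\|\chi^{-1}F\|_{L^2L^2}.\tag{2.3}$$

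### The path

Given $C^{1,1}$ functions $\lambda(t)>0$ and $p(t)$, put $ds=dt/\lambda^2$, $x=pe_1+\lambda y$, and
$$b=\lambda\dot\lambda,\quad\kappa=\tfrac12\lambda\dot p,\quad\mu=-\lambda^3\ddot\lambda,\quad a=-\tfrac12\lambda^3\ddot p,\quad U=\tfrac14\mu|y|^2+ay_1.$$
A function $f(t,x)$, seen in the frame of the soliton, is
$$f^\flat(s,y)=\lambda e^{-i\Phi}f(t,x),\qquad\Phi=\tfrac14b|y|^2+\kappa y_1+s+\tfrac14\int^t\dot p^2.$$
We denote the inverse map by $v\mapsto v^\sharp$. A computation gives
$$\lambda^2\big((i\partial_t+\Delta)f\big)^\flat=(i\partial_s+\Delta-1+U)f^\flat.\tag{2.4}$$

Let $\beta\ge1$ and let $1/\tau$ be an even integer. We always take $\tau$ small depending on $\beta$; in particular, $\beta^6\tau$ is small. A *stage* is a time interval $J$ of length one, divided into *legs* of length $\tau$. To each endpoint of a leg we attach a number $\ell\in(0,\tau^{10}]$. On the first half of the first leg, translated to $[0,\tau]$, we set
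$$\lambda=\begin{cases}\ell+\beta^2t^2/4\ell,&0\le t\le2\ell/\beta,\\\beta t,&2\ell/\beta\le t\le\tau/4,\\\beta\big(\tau^2/8-(t-\tau/2)^2\big)^{1/2},&\tau/4\le t\le\tau/2,\end{cases}\qquad p=\begin{cases}\ell\big(2(t/\tau\ell)^2-(t/\tau\ell)^3\big),&t\le\tau\ell,\\t/\tau,&t\ge\tau\ell.\end{cases}$$
The same formulas, with the number $\ell$ of the other endpoint, define $\lambda(\tau-t)$ and $1-p(\tau-t)$. The other legs are alike, with $p$ replaced by $1-p$ on every second leg.

Each leg has five *parts*, according to the formula for $\lambda$: two ends, two slopes and a top. We have $\lambda\le\beta\tau$, $|\dot\lambda|\le\beta$, $|b|\le\beta^2\tau$ and $|\kappa|\le\beta$. Moreover:

- On a slope, $U=0$.
- On the top, $a=0$, $\mu=\beta^4\tau^2/8$, and the $s$-length is $\approx(\beta^2\tau)^{-1}$.
- On an end, $|\kappa|\le1$, $|\mu|\lesssim(\beta\ell)^2$, and the $s$-length is $\approx(\beta\ell)^{-1}$. Here $a=0$, except on an interval of $s$-length $\approx\tau/\ell$ where $|a|\lesssim(\ell/\tau)^2$.

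In this section, $o(1)$ denotes a quantity which tends to zero when first $\tau\to0$ and then $\beta\to\infty$, uniformly in the numbers $\ell$. For instance, $\int_J\langle\kappa\rangle^{-c}dt=o(1)$ for every $c>0$.

We divide each part into *windows* $W_j=[t_j,t_{j+1})$ of $s$-length between $1$ and $2$. Let $s_j,\lambda_j,\kappa_j$ be the values at $t_j$. Then $|W_j|\approx\lambda_j^2$. Put $\mu_j=\beta^4\tau^2/8$ if $W_j$ lies in a top and $\mu_j=0$ otherwise, and
$$d_j=\sup_{W_j}\big(|\mu-\mu_j|+|a|\big)+|\mu_{j+1}-\mu_j|+\mu_j^2+\lambda_j^6.$$
The mass needed to keep the soliton on its path during $W_j$ will be of order $d_j^{2/3}$. By the list above, the sum of these numbers over a leg is $\lesssim(\beta^2\tau)^{4/3}+(\beta\tau^{10})^{1/3}+\beta^2\tau^3$. Hence
$$\sum_{W_j\subset J}d_j^{2/3}\lesssim\beta^{8/3}\tau^{1/3}=o(1).\tag{2.5}$$

### Free estimates

For $\sigma\in\{0,\frac12\}$, define
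$$\|f\|_{Y_\sigma}=\|\chi f^\flat\|_{L^2_sH^\sigma},\qquad\|F\|_{Y_\sigma'}=\|\chi^{-1}\lambda^2F^\flat\|_{L^2_sH^{-\sigma}},\qquad|f|_j=\|\chi^2f^\flat\|_{(L^\infty_sL^2\cap L^4_sL^4)(W_j)}.$$
The first two norms are dual for $dx\,dt$. A slowly varying wave is almost constant near the soliton, but it has frequency $\kappa$ in the frame. We therefore measure constants separately. For $0<\varpi\le1$, let
$$\|f\|_{j,\varpi}=\inf_{c\in\mathbb C}\Big(\|f-c\|_{Y_{1/2}(W_j)}+|f-c|_j+\varpi\lambda_j|c|\Big),$$
$$\|f\|_X^2=\sum_j\|f\|_{j,1}^2,\qquad\|F\|_{X'}^2=\|F\|_{Y_{1/2}'}^2+\sum_j\lambda_j^{-2}\Big|\int_{W_j}\!\int F\,dx\,dt\Big|^2.$$
If the term $|f-c|_j$ is omitted, $X'$ is the dual of $X$. Also $|f|_j\lesssim\|f\|_{j,1}$, $X\subset Y_0$ and $Y_0'\subset X'$. For a number $k\ge1$, to be fixed in Section 4, we set
$$[f]_j=\|f\|_{j,\varpi_j},\qquad\varpi_j=\min(1,k/|\kappa_j|)^{1/6}.$$

**Lemma 2.2.** *Let $I$ be a part of a leg. The following hold on $I$.*

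1. $\|e^{it\Delta}f\|_{Y_{1/2}}\lesssim\|f\|_{L^2}$.
2. $\|\mathcal D_IF\|_{Y_{1/2}}\lesssim\|\mathcal D_IF\|_{Y_0}+\|F\|_{Y'_{1/2}}$.
3. *One can write $F=F_0+F_1$ with $\|\mathcal D_IF_0\|_{Y_{1/2}}+\|F_1\|_{Y_0'}\lesssim\|F\|_{Y'_{1/2}}$.*
4. $|f|_j\lesssim\|f\|_{Y_{1/2}(W_j)}+\|(i\partial_t+\Delta)f\|_{Y'_{1/2}(W_j)}$.

**Proof.** Replace $\lambda$ by $\ell$ on an end and by $\beta\tau/4$ on the top. Replace $p$ by the affine function with which it agrees on the slopes. The new frame has $U=0$. It differs from the old one by a bounded dilation, translation and modulation, by a factor $e^{ic|y|^2}$ with $|c|\lesssim1$, and by a bi-Lipschitz change of time. The margin between the weights $\chi$ and $\langle y\rangle^{-5}$ absorbs these changes.

From $\langle y\rangle^{-5}H^{-1/2}$ to $\langle y\rangle^5H^{1/2}$, the resolvent $(-\Delta-E-i0)^{-1}$ is the sum of an operator bounded uniformly in $E\in\mathbb R$ and of
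$$F\mapsto-\frac1{4\pi}1_{|E|\le1}\log|E|\int F.$$
This is Agmon's estimate [1] for $|E|\ge1$, and the expansion of the Hankel function for $|E|\le1$. The last operator is symmetric, so the spectral density is bounded, which gives 1.

By Plancherel's theorem in time, the Duhamel integral is the sum of a term controlled by $\|F\|_{Y'_{1/2}}$ and of a function of $s$ alone, which vanishes if $\int F\,dy=0$. This gives 2, and it gives 3 with $F_1=\pi^{-1}e^{-|y|^2}\int F\,dy$ in the new frame.

For 4, by (2.4), $\chi^2f^\flat$ solves the free equation with a source whose norm in $L^2_s(\langle y\rangle^{-5}H^{-1/2})$ is bounded by the right-hand side. Start from a time at which $\|\chi^2f^\flat\|_{L^2}$ is at most its mean, and use the dual smoothing estimate and (1.4). ∎

Constants solve the free equation. So, by 4, the term $|f-c|_j$ may be ignored when we estimate free waves or Duhamel integrals of sources in $X'$.

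**Lemma 2.3.** *Let $I$ and $I'$ be unions of consecutive parts of two different legs, at distance $T\ge\tau/4$. The operator $F\mapsto\int_{I'}e^{i(t-t')\Delta}F\,dt'$ maps $X'(I')$ to $X(I)$ with norm at most*
$$\varkappa(T)=\frac\tau T\Big(CT^{1/12}+C_\beta\min\big(T^{1/12},\tau/T\big)\Big).$$
*Moreover, for $0<\eta\le1$,*
$$\sum_{1\le l\le\eta/\tau}\varkappa(l\tau)\lesssim\eta^{1/12}+o(1).\tag{2.6}$$

**Proof.** Let $D=\frac{p(t)-p(t')}{t-t'}$ and $\phi=\frac14(t-t')D^2$. Then
$$\partial_t\partial_{t'}\phi=-\frac{(\dot p(t)-D)(\dot p(t')-D)}{2(t-t')}.$$
Use the variables $t/\tau$ and $t'/\tau$. Suppose that both are at distance at least $h=T^{1/6}/4$ from the endpoints of their legs. Then $\tau\dot p=\pm1$ at both times. The soliton has turned in between, so $1-\tau|D|\gtrsim h$. Thus the mixed derivative of $\phi$ has modulus $\gtrsim h^2/T$, while all derivatives are $O(1/T)$.

Let $\mathcal T$ be an operator with phase $\phi$ and a Lipschitz amplitude of norm one, restricted to this region. By one integration by parts, the kernel of $\mathcal T^*\mathcal T$ at distance $d$ from the diagonal is $\lesssim\min(1,T/h^4d)\le h^{-2}(T/d)^{1/2}$. So $\|\mathcal T\|\lesssim h^{-1}T^{1/4}$. The discarded region contributes $O(h^{1/2})$ in Hilbert–Schmidt norm. Both bounds are $O(T^{1/12})$. In particular, the scalar kernel
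$$K^0(t,t')=K_{t-t'}\big((p(t)-p(t'))e_1\big)$$
has norm $\lesssim(\tau/T)T^{1/12}$ on $L^2(dt)$.

For fixed $y,y'$, the kernel $K_{t-t'}(x-x')$ is $K^0e^{i\psi}$, where $\psi$ is a quadratic polynomial in $(y,y')$ whose coefficients have Lipschitz norm at most $C_\beta$ in $(t/\tau,t'/\tau)$. Derivatives in $y$ and $y'$, including those of $\Phi$, cost a factor $C_\beta$ and a polynomial absorbed by $\chi$. So the norm from $Y'_{1/2}$ to $Y_{1/2}$ is at most $C_\beta(\tau/T)T^{1/12}$.

Alternatively, replace $K_{t-t'}(x-x')$ on $W_j\times W_{j'}$ by the constant $K^0(t_j,t_{j'})$. The error and its derivatives in $y,y'$ are bounded by $C_\beta\tau/T^2$ times a polynomial, so the error has norm at most $C_\beta(\tau/T)^2$. The norm of the piecewise constant kernel from $X'$ to $X$ is controlled by its norm on $L^2(dt)$, hence by that of $K^0$ up to the same error. This proves the bound. For (2.6), bound the minimum by the geometric mean. ∎

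From now on $\mathcal D=\mathcal D_J$, and $F=F_0+F_1$ denotes the splitting of Lemma 2.2 performed on each part.

**Lemma 2.4.** *On a stage,*
$$\|f\|_X\lesssim\|f\|_{BV^{3/2}},\qquad\|\mathcal DF\|_{BV^2}\lesssim\|F\|_{X'},$$
$$\|\mathcal DF\|_X\lesssim\|\mathcal DF\|_{Y_0}+\|F\|_{X'},\qquad\|\mathcal DF_0\|_X\lesssim\|F\|_{X'}.$$

**Proof.** Between parts of equal or adjacent legs, the operator of Lemma 2.3 is bounded, by Lemma 2.2(1) and its dual. The other pairs are summed by (2.6). The $TT^*$ argument gives $\|e^{it\Delta}f\|_X\lesssim\|f\|_{L^2}$.

This estimate and its dual remain true after truncation to any time interval, since at most two windows are cut and Lemma 2.2 applies to them. The first two estimates follow, by decomposition into atoms with $q=2$ and by duality. For the last two, the action of a part on the later ones has just been bounded, and its action on itself is given by Lemma 2.2(2) and (3). ∎

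### The perturbed equation

A function $\theta$ on $J$ is *admissible* if it is constant on each window and has oscillation at most $c_0$, a small absolute constant fixed below. We set $\mathcal Pf=\lambda^{-2}(P_\theta f^\flat)^\sharp$. This operator is bounded from $Y_0$ to $Y_0'$.

**Proposition 2.5.** *There is an absolute constant $C_0\ge1$ with the following property. If $\theta$ is admissible and $(i\partial_t+\Delta+\mathcal P)f=F+F^*$ on $J$, then*
$$\|f\|_{S\cap X}\le C_0\big(\|f(\inf J)\|_{L^2}+\|F\|_{X'}+\|F^*\|_{S'}\big).$$

**Proof.** We proceed in three steps.

**Step 1.** We show that if $I$ is an interval contained in two legs and $f=f_0+\mathcal D_I(F-\mathcal Pf)$, then
$$\|f\|_{Y_0(I)}\lesssim\|f_0\|_{Y_0(I)}+\|F\|_{Y_0'(I)}.\tag{2.7}$$
By the description of the parts, $I$ is the union of a bounded number of intervals whose $s$-length $L$ satisfies
$$(1+L)^2\sup|\mu|+(1+L)^3\sup a^2\le c_0^2.$$
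Each acts boundedly on the later ones by Lemma 2.2(1), so we may assume that $I$ is one of them.

The propagator of $i\partial_s+\Delta-1+U$ from $s'$ to $s=s'+\sigma$ has kernel $(4\pi i\tilde\sigma)^{-1}e^{i\mathcal A}$. Here $\tilde\sigma=(t-t')/\lambda(t)\lambda(t')$, and $\mathcal A$ is the least action from $y'$ to $y$ for the Lagrangian $\frac14|y_s|^2-1+U$. Since $\tilde\sigma_{ss}=\mu\tilde\sigma$, we have $\tilde\sigma=\sigma(1+O(|\mu|\sigma^2))$, where $|\mu|$ and $|a|$ stand for suprema. Comparison with the straight path gives
$$\Big|\mathcal A-\frac{|y-y'|^2}{4\sigma}+\sigma\Big|\lesssim\big((|\mu|+|a|)\sigma+a^2\sigma^3\big)\langle y\rangle^2\langle y'\rangle^2.$$
So the kernel differs from the one with $U=0$ by
$$O\big(|\mu|(1+\sigma)+|a|+a^2\sigma^2\big)\langle y\rangle^2\langle y'\rangle^2.$$
The two Duhamel operators therefore differ by $O(c_0)$ from $Y_0'$ to $Y_0$ (a comparison of this kind is used in [3]). Freezing $\theta$ changes $\mathcal P$ by $O(c_0)$. For $c_0$ small, (2.7) follows from (2.3).

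**Step 2.** Let $f=\mathcal DG$ with $G=F-\mathcal Pf$. We show that $\|f\|_{Y_0}\lesssim\|F\|_{Y_0'}$ on $J$. The point is that the constant of (2.7) does not accumulate over the legs $I_1,I_2,\dots$

Let $\vartheta(t)$ rise smoothly from $0$ to $1$, at scale $\tau$, on the top of $I_{l-1}$. On $I_{l-1}\cup I_l$,
$$\vartheta f=\mathcal D(\vartheta G)+\vartheta\,\mathcal D_{I_1\cup\dots\cup I_{l-2}}G+Z,\qquad Z=\vartheta\,\mathcal D_{I_{l-1}}G-\mathcal D_{I_{l-1}}(\vartheta G).$$
We claim that, for some $G_1$ supported in $I_{l-1}$,
$$Z=\mathcal DG_1+Z_1,\qquad\|G_1\|_{Y_0'}+\|Z_1\|_{Y_0}\le o_\tau(1)\|G\|_{Y_0'(I_{l-1})},\tag{2.8}$$
where $o_\tau(1)\to0$ as $\tau\to0$ for fixed $\beta$. Normalize the last norm to be $1$. On $I_l$ we have $Z=\mathcal D((1-\vartheta)1_{I_{l-1}}G)$, which is $o_\tau(1)$ by Lemma 2.3.

On $I_{l-1}$, pass to the Galilean frame of this leg, where $|x|\lesssim\beta\tau\langle y\rangle$. The kernel of $Z$ is $-i(\vartheta(t)-\vartheta(t'))K_{t-t'}(x-x')=O(1/\tau)$. Replacing its exponential by $1$ costs $O(\beta\tau^{1/2})$ in Hilbert–Schmidt norm. There remains
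$$c(t)=-\frac1{4\pi}\int_{I_{l-1}\cap\{t'<t\}}\frac{\vartheta(t)-\vartheta(t')}{t-t'}\int G(t',x')\,dx'\,dt'.$$
This function vanishes before the top, and satisfies $|c|\lesssim\tau^{-1/2}$ and $|c(t)-c(t')|\lesssim\tau^{-1}|t-t'|^{1/2}$. Cut it off smoothly at distance $\eta\tau$ from the end of the leg. The result $c_\eta$ differs from $c$ by $O(\eta^{1/2})$ in $Y_0$. Put
$$G_1=-|\log\tau|^{-1}c_\eta(t)\,\tau^{-2}e^{-|x|^2/4\tau^2}.$$
Then $\|G_1\|_{Y_0'}\le C_{\eta,\beta}/|\log\tau|$. On $I_{l-1}$,
$$\mathcal DG_1=\frac i{|\log\tau|}\int_0^\tau c_\eta(t-\sigma)\frac{e^{-|x|^2/4(\tau^2+i\sigma)}}{\tau^2+i\sigma}\,d\sigma=c_\eta(t)+O_{\eta,\beta}\Big(\frac{\tau^{-1/2}\langle y\rangle^2}{|\log\tau|}\Big).$$
On $I_l$, $\mathcal DG_1$ is small by Lemma 2.2(1). Letting $\eta\to0$ slowly proves (2.8).

Now (2.7), applied to $\vartheta f$, and Lemma 2.3 give
$$\|f\|_{Y_0(I_l)}\lesssim\|F\|_{Y_0'(I_{l-1}\cup I_l)}+o_\tau(1)\|G\|_{Y_0'(I_{l-1})}+\sum_{q\ge2}\varkappa(q\tau)\|G\|_{Y_0'(I_{l-q})}.$$
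Multiply by $e^{-Rl\tau}$ and take $\ell^2$ norms. By (2.6), $\sum_q\varkappa(q\tau)e^{-Rq\tau}$ is small if $R$ is a large absolute constant and $\tau$ is small. So the terms containing $f$ are absorbed.

**Step 3.** In general, subtract from $f$ the function $\mathcal DF_0$, and the solution of the free equation with the same data and source $F^*$. Both are controlled in $S\cap X$ by (1.4) and Lemma 2.4. The remainder has zero data and a source controlled in $Y_0'$. Step 2 bounds it in $Y_0$, and Lemma 2.4 then bounds it in $S\cap X$. ∎

The next result says that $\mathcal P$ averages to $V$.

**Proposition 2.6.** *Fix $k$, and let $\mathcal K$ be compact in $C(J;L^2)$ and bounded in $BV^{4/3}$. For $w\in\mathcal K$ and admissible $\theta$, let $f$ solve $(i\partial_t+\Delta+\mathcal P)f=(V-\mathcal P)w$ with zero data. Then, uniformly in $w$ and $\theta$,*
$$\max_j|w|_j+\Big(\sum_j[w]_j^2\Big)^{1/2}+\|f\|_{S\cap X}=o(1).$$

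**Proof.** The left-hand side is $\lesssim\|w\|_{BV^{3/2}}$, by Lemma 2.4 and Proposition 2.5. Mollifications in $x$ converge uniformly on $\mathcal K$ in $L^\infty L^2$, hence in $BV^{3/2}$. So we may assume that the functions $w$ and their $x$-derivatives are uniformly bounded and equicontinuous. Constants below may depend on these bounds.

**Step 1.** Let $c_j=w(t_j,p(t_j)e_1)$. Then $\|w-c_j\|_{Y_{1/2}(W_j)}+|w-c_j|_j=o(1)\lambda_j$. Also $\sum\varpi_j^2\lambda_j^2=o(1)$. This settles the first two terms.

Let $F=2\lambda^{-2}Q(y)^2c_j$ on $W_j$. The function $c_j^\flat$ oscillates like $e^{-i\kappa y_1}$. So each of the three terms of $\mathcal Pc_j$ is $O(\langle\kappa_j\rangle^{-1/2}\lambda_j)$ in $Y'_{1/2}(W_j)$. The two terms other than $F$ satisfy the same bound in $X'(W_j)$, because their integrals in $x$ are also oscillatory. Hence
$$\|\mathcal Pw-F\|_{X'}+\|F\|_{Y'_{1/2}}+\|F_1\|_{Y_0'}=o(1),\qquad\|F\|_{Y_0'(I)}\lesssim|I|^{1/2}.$$
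Let $Z=\mathcal D(Vw-F_0)$. Then $f-Z$ solves the perturbed equation with source $F_0-\mathcal Pw-\mathcal PZ$. By Proposition 2.5, it suffices to show that $\|Z\|_{S\cap X}=o(1)$.

**Step 2.** Divide $J$ into intervals $J^l$ of length $\approx\eta$ made of whole legs. We estimate $Z$ on $J^l$.

For sources in $J^{l'}$ with $l'\le l-2$, the kernel $K_{t-t'}$ is smooth. As $\tau\to0$, $F$ converges weakly to $Vw$, because $\int2\lambda^{-2}Q(y)^2dx=2M$ and $p$ is equidistributed in $[0,1]$. So the wave produced by $Vw-F$ tends to zero locally uniformly, with polynomially bounded derivatives. It is therefore $o(1)$ in $X$. The same holds for the wave produced by $F_1$, by Lemma 2.3.

Now consider sources in $J^{l-1}\cup J^l$. There $Vw$ has norm $O(\eta^{3/4})$ in $S'$, which gives $O(\eta^{1/4})$ after square summation in $l$. The source $F_0$ contributes $o(1)$ from equal or adjacent legs, by Lemma 2.2, and $O(\eta^{1/12})+o(1)$ from the other legs, by (2.6). Since $\eta$ is arbitrary, $\|Z\|_X=o(1)$.

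Finally, let $f_l=\int_{J^l}e^{-it\Delta}(Vw-F)\,dt$. The same bounds give $(f_l,f_{l'})=o(1)$ for $|l-l'|\ge2$, and $\sum\|f_l\|_{L^2}^2\lesssim\eta^{1/12}+o(1)$. A portion of one interval contributes $O(\eta^{1/2})$. Thus $\|Z\|_{L^\infty L^2}=o(1)$. As $Z$ is bounded in $BV^2$, it is $o(1)$ in $BV^3$, hence in $S$. ∎

## 3. Preliminary results

### The averaged equation

Define $-\Delta-V$ by its quadratic form on $H^1$. The trace on $\Sigma$ is compact, so the essential spectrum is $[0,\infty)$. Logarithmic cutoffs show that the bottom of the spectrum is negative. It is a simple eigenvalue $-\omega_0$, with a positive normalized eigenfunction $\varphi_0$.

Bifurcation from this eigenvalue (as in [24]) gives, for all small $m>0$, real solutions $(\omega,\varphi)$ of (1.5), smooth in $m$. As $m\to0$, $\omega\to\omega_0$, and both $m^{-1/2}\varphi$ and $2m^{1/2}\partial_m\varphi$ tend to $\varphi_0$ in $H^1$. Since $\varphi=(\omega-\Delta)^{-1}(V\varphi+\varphi^3)$, the function $\varphi$ is bounded and decays exponentially.

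We need solutions of
$$iw_t+\Delta w+Vw+|w|^2w=0\tag{3.1}$$
with prescribed radiation. As in [7], the radiation is very small near the bound state. Given $T\ge1$ and a free wave $r$, set
$$\|r\|_*=\sup_{t\le-T}t^4\|\langle x\rangle^{-4}r(t)\|_{L^\infty},\qquad|||r|||=\|r\|_{L^2}+\sup_{t\le-T}|t|\,\|r(t)\|_{L^\infty}+\|r\|_*.$$

**Lemma 3.1.** *Let $m$ be small, and let $\delta$ be small depending on $m$. To each $r$ with $|||r|||\le\delta$ one can associate $g[r]$, independently of $T$, such that $e^{i\omega t}\varphi+r+g[r]$ solves (3.1) on $(-\infty,-T]$ and, for $t\le-T$,*
$$\|g[r](t)\|_{L^2}\le C_m\frac\delta{|t|},\qquad\|g[r](t)-g[r'](t)\|_{L^2}\le C_m\big(\delta^2\|r-r'\|_{L^2}+\|r-r'\|_*\big).$$

**Proof.** Constants may depend on $m$. Put $\tilde r=e^{-i\omega t}r$, $\tilde g=e^{-i\omega t}g$ and $v=\tilde r+\tilde g$. The equation is $\tilde g_t=\mathcal L_\varphi\tilde g+iG$, where
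$$\mathcal L_\varphi f=i\big(\Delta f+Vf-\omega f+\varphi^2(2f+\overline f)\big),$$
$$G=V\tilde r+\varphi^2(2\tilde r+\overline{\tilde r})+\varphi(2|v|^2+v^2)+|v|^2v.$$
We have $\mathcal L_\varphi(i\varphi)=0$ and $\mathcal L_\varphi\partial_m\varphi=i(\partial_m\omega)\varphi$. The complementary subspace $(f,\varphi)=(f,i\partial_m\varphi)=0$ is invariant. For small $m$, the conserved linearized energy is equivalent there to $\|f\|_{H^1}^2$. So the flow on this subspace is uniformly bounded in $H^1$, in $H^{-1}$ by symplectic duality, and in $L^2$ by interpolation.

Let $g$ be the solution on $t\ge-T'$ which vanishes at $-T'$. Write $\|\cdot\|_t$ and $\|\cdot\|_t'$ for the norms of $S$ and $S'$ on $[t-1,t]\cap[-T',\infty)$. By the above and (1.4),
$$\|g\|_t\lesssim\sum_{l\ge0}\|G\|'_{t-l}+\int_{-T'}^t|(\tilde g,\varphi)|,\qquad\|G\|_t'\lesssim\delta t^{-4}+\delta^3t^{-2}+\|g\|_t^2,\tag{3.2}$$
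as long as $g$ is small. To estimate $(\tilde g,\varphi)$ we use the conservation of mass:
$$2(\tilde g,\varphi)+2(\tilde r,\varphi)+2(r,g)+\|g\|_{L^2}^2\ \text{ is constant}.\tag{3.3}$$
The derivative of $(r,g)$ is $(\tilde r,i|v|^2\tilde g)$, plus terms in which $\tilde r$ is multiplied by $\varphi$ or $V$. Its $L^1$ norm on $[t-1,t]$ is $\lesssim\delta t^{-4}+\delta^3t^{-2}\|g\|_t+\delta\|g\|_t^3$.

Suppose that $\|g\|_t\le C_1\delta/|t|$. Then (3.3) gives $|(\tilde g,\varphi)|\lesssim(\delta+C_1^2\delta^2)t^{-2}$, and (3.2) gives $\|g\|_t\lesssim(\delta+C_1^2\delta^2)/|t|$. By continuity, the supposed bound holds on $[-T',-T]$ for a suitable $C_1$ and small $\delta$.

Let $g'$ correspond to $r'$ and to a time $T''\ge T'$. Put
$$D=\sup_{t\ge-T'}|t|^{1/2}\|g-g'\|_t,\qquad d=\delta^2\|r-r'\|_{L^2}+\|r-r'\|_*.$$
Take differences in the same multilinear estimates. The difference of the sources is $\lesssim dt^{-2}+\delta D|t|^{-3/2}$. So is $(\tilde g-\tilde g',\varphi)$, up to $O(T'^{-2})$ coming from the values at $-T'$, where $\|g'\|_{L^2}\lesssim1/T'$. Hence $D\lesssim d+\delta D+T'^{-1/2}$. With $r=r'$, this shows that $g$ converges as $T'\to\infty$. The limit $g[r]$ satisfies both estimates. ∎

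### The pulses

Fix a nonzero $\vartheta\in C_c^\infty(0,1)$ with $\vartheta\ge0$. Let $\nu_1=c(1,1)$, $\nu_2=c(-1,1)$ and $\nu_3=\nu_1+\nu_2$, where $c>0$ is so small that, for $l=1,2$,
$$\int\cos(\nu_l\cdot y)Q^2\ne0,\qquad\int\cos(\nu_l\cdot y)Q\Lambda Q=\frac12\int(\nu_l\cdot y)\sin(\nu_l\cdot y)Q^2\ne0.\tag{3.4}$$
For $\alpha\in\mathbb R^6$ with $|\alpha|\le\alpha_0$ and $\zeta\in\mathbb C$ with $|\zeta|\le1$, the *model pulse* is
$$R^{\alpha,\zeta}(s,y)=\sum_{l=1}^3e^{i(k\nu_l\cdot y-k^2|\nu_l|^2s)}R_l(s,y),$$
$$R_1=\vartheta\,(1+\pi_1e^{i\nu_2\cdot y}),\qquad R_2=\vartheta\,(1+\pi_2e^{i\nu_1\cdot y}),\qquad R_3=\zeta'\vartheta,$$
$$\pi_1=\alpha_1+\alpha_2s+i(\alpha_3+\alpha_4s),\qquad\pi_2=i(\alpha_5+\alpha_6s).$$
The number $\zeta'$ is defined by
$$-4\iint QR_1R_2\overline{R_3}\,dy\,ds=i\zeta.\tag{3.5}$$
We fix $\alpha_0>0$ small, so that $\zeta'$ is well defined and bounded. The parameter $\alpha$ will act on the scale and the position of the soliton, and $\zeta$ on its mass. All three waves travel upwards, so they cross the line $x_2=0$ only once.

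We now consider a path on $(-\infty,-1]$ made of stages $J_n=[-n-1,-n]$, $n\ge1$, with parameters $\beta_n,\tau_n$. Given $(A_j,\alpha_j,\zeta_j)$ for each window, with $A_j\ge0$ and finitely many $A_j$ nonzero, let
$$\widetilde R=\big(A_jR^{\alpha_j,\zeta_j}(s-s_j,\cdot)\big)^\sharp\ \text{ on }W_j,\qquad\|A\|^2=\sum_jA_j^2.$$

**Lemma 3.2.** *Let $k$ be large, and let $\sup_n\beta_n^6\tau_n$ be small depending on $k$. There are free waves $r_j$, each depending continuously on $(A_j,\alpha_j,\zeta_j)$, such that $r=\sum r_j$ has the following properties.*

1. *On every stage, $\|r-\widetilde R\|_X+\|\mathcal P\widetilde R\|_{X'}\lesssim k^{-1/6}\|A\|$.*
2. *If $A_j=0$ outside $J_n$, then $\|r\|_{L^2}\le C_k\|A\|$ and, for $t$ at distance $T\ge1$ from $J_n$,*
$$\|r(t)\|_{L^\infty}\le C_kT^{-1}\|A\|,\qquad\|\langle x\rangle^{-4}r(t)\|_{L^\infty}\le C_k(\beta_n\tau_n)^2T^{-4}\|A\|.$$

**Proof. Step 1.** Definition of $r_j$. The model pulse is a sum of five terms $\tilde\vartheta(s)e^{i(\xi\cdot y-(1+|\xi|^2)s)}$, where $\xi=k\nu+\nu'$, and $\nu,\nu'$ and $\tilde\vartheta\in C_c^\infty(0,1)$ do not depend on $k$. Choose $F\in C_c^\infty(\mathbb R^2)$, linearly in $\tilde\vartheta$, with $F(-2s\nu)=\tilde\vartheta(s)$. Let $F_k$ be its smooth truncation to frequencies at most $k$. Then
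$$e^{is(\Delta-1)}\big(e^{i\xi\cdot y}F_k(y/k)\big)=e^{i(\xi\cdot y-(1+|\xi|^2)s)}\big(e^{is\Delta/k^2}F_k\big)\Big(\frac{y-2s\xi}k\Big).$$
The last factor differs from $\tilde\vartheta(s)$ by $O(k^{-1}\langle s\rangle\langle y\rangle)$. By non-stationary phase it is $O(\langle s\rangle^{-8}\langle y\rangle^8)$, and its gradient satisfies this bound with an extra factor $k^{-1}$. So the difference is $O(k^{-2/3}\langle s\rangle^{-2}\langle y\rangle^4)$.

Half a derivative costs $k^{1/2}$. Adding the five terms, we obtain a Schwartz function $f^{\alpha,\zeta}$, with compact Fourier support in $\{\xi_2\ge1\}$, such that
$$\big\|\chi\big(e^{is(\Delta-1)}f^{\alpha,\zeta}-R^{\alpha,\zeta}(s)\big)\big\|_{H^{1/2}\cap L^\infty}\lesssim k^{-1/6}\langle s\rangle^{-2}.\tag{3.6}$$
Let $r_j$ be the free wave with $r_j^\flat(s_j)=A_je^{-ib(t_j)|y|^2/4}f^{\alpha_j,\zeta_j}$. Up to a Galilean phase,
$$r_j(t,x)=\frac{A_j}{\lambda_j}\big(e^{i\sigma\Delta}f^{\alpha_j,\zeta_j}\big)\Big(\frac{x-(p(t_j)+(t-t_j)\dot p(t_j))e_1}{\lambda_j}\Big),\qquad\sigma=\frac{t-t_j}{\lambda_j^2}.$$
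Integration by parts in $\xi_2$ gives, for every $q$ and also for derivatives,
$$|e^{i\sigma\Delta}f^{\alpha,\zeta}(y)|\le C_{k,q}\langle\sigma\rangle^{-q}\langle y_2\rangle^q.\tag{3.7}$$

**Step 2.** Proof of 2. For a free wave $f$, $|(r_j,f)|\le C_kA_j|f|_j$. So the $L^2$ bound follows from Lemma 2.4 by duality. The dispersive estimate and (3.7) give $|r_j|\le C_kA_j\lambda_j/T$ and $|r_j|\le C_kA_j\lambda_j^3\langle x\rangle^4/T^4$. We conclude by the Cauchy–Schwarz inequality, since $\sum\lambda_j^2\lesssim1$ on a stage.

**Step 3.** Proof of 1. The bound for $\mathcal P\widetilde R$ holds because $R^{\alpha,\zeta}$ oscillates in $y_2$ at frequency $\approx k$.

Consider $r_j$ on a window $W_{j'}$, and let $\varrho=\lambda_{j'}/\lambda_j$. Since $(\lambda^2)_t=2b$ is small, $\varrho^2\lesssim\langle\sigma\rangle$, and $\langle\sigma\rangle$ is essentially constant on $W_{j'}$. We claim that
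$$\|r_j\|_{j',1}\le C_kA_j\,\varrho\,\langle\sigma\rangle^{-3}.\tag{3.8}$$
By (3.7) with $q=10$, $|r_j^\flat|\le C_kA_j\varrho\langle\sigma\rangle^{-5}\langle y\rangle^{10}$.

If the two windows lie in the same leg, then $\lambda_{j'}|\dot p(t)-\dot p(t_j)|\lesssim1+\varrho$. So a derivative in $y$ costs $\langle\sigma\rangle^{1/2}\langle y\rangle$, and (3.8) holds with $c=0$ in the definition of the norm.

Suppose that they lie in different legs. At any time, either $|\kappa|\le1$, or $\kappa^4\lambda^2$ is at most $\beta^6\tau$ times the distance to the nearest endpoint of the leg. Hence $\langle\kappa_j\rangle^4+\langle\kappa_{j'}\rangle^4\varrho^2\lesssim\langle\sigma\rangle$. Take $c=r_j(t_{j'},p(t_{j'})e_1)$. By the mean value theorem, $(r_j-c)^\flat$ and its gradient satisfy the above bound for $r_j^\flat$, multiplied by
$$\big(\varrho\langle\kappa_j\rangle\langle\kappa_{j'}\rangle^2+\varrho^2\langle\kappa_j\rangle^2\langle\kappa_{j'}\rangle\big)\langle y\rangle^2\lesssim\langle\sigma\rangle^{3/2}\langle y\rangle^2.$$
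This proves (3.8).

For fixed $j$, $\sum_{j'}\varrho^2\langle\sigma\rangle^{-2}\lesssim\int\langle\sigma\rangle^{-2}d\sigma\lesssim1$. For fixed $j'$,
$$\sum_j\langle\sigma\rangle^{-2}\lesssim\int\frac{\lambda(t)^2\,dt}{\lambda(t)^4+|t-t_{j'}|^2}\lesssim1.$$
Indeed, $\lambda(t)\approx\lambda_{j'}$ when $|t-t_{j'}|\le\lambda_{j'}^2$, and $|\lambda(t)-\lambda_{j'}|\lesssim\min(|t-t_{j'}|^{3/4},1)$ in general. By Schur's test, the pairs with $|\sigma|\ge D$ contribute at most $C_kD^{-1}\|A\|$. Fix $D$ so that this is at most $k^{-1/6}\|A\|$.

For $|\sigma|\le2D$, we use (2.4). As $b,\mu,a\to0$, the function $r_j^\flat/A_j$ converges in the Schwartz class to $e^{i(s-s_j)(\Delta-1)}f^{\alpha_j,\zeta_j}$. So the remaining pairs are handled by (3.6). ∎

### The effect of one pulse

Set $Q_j=Q+\mu_j\rho$ and
$$\Gamma(\varepsilon)=\big((\varepsilon,i\Lambda Q),(\varepsilon,|y|^2Q),(\varepsilon,i\nabla Q),(\varepsilon,yQ)\big)\in\mathbb R^6,$$
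$$\mathfrak m_j(\varepsilon)=2(Q_j,\varepsilon)+(B\varepsilon,\varepsilon)=\|Q_j+\varepsilon\|_{L^2}^2-\|Q_j\|_{L^2}^2-N(\varepsilon,\varepsilon).$$
Let $v$ be close to $e^{i\theta}Q$. Let $\theta_j$ be the argument of $\int v\rho$ close to $\theta$, and $\varepsilon'=e^{-i\theta_j}v-Q_j$, so that $(\varepsilon',i\rho)=0$. We call $(\Gamma(\varepsilon'),\mathfrak m_j(\varepsilon'))$ the *defect* of $v$. By the implicit function theorem, there is a unique small $\psi\in\mathcal N$ such that $\varepsilon=\varepsilon'+\psi$ satisfies
$$(\varepsilon,i\rho)=0,\qquad\Gamma(\varepsilon)=0,\qquad\mathfrak m_j(\varepsilon)=0.\tag{3.9}$$
The size of $\psi$ is controlled by the defect. The *reset* of $v$ is $e^{i\theta_j}(Q_j+\varepsilon)$.

A *controlled solution* is a function $u$ which solves (1.1) on each window, and for which $u^\flat$ is replaced by its reset at each $t_j$. It is a true solution if all the defects vanish. On $W_j$ we write
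$$u^\flat=e^{i\theta_j}(Q_j+\varepsilon),\qquad z=(e^{i\theta_j}\varepsilon)^\sharp.$$
We denote by $(\Gamma_j^+,\mathfrak m_j^+)$ the defect at the end of $W_j$.

**Lemma 3.3.** *Let $u$ be a controlled solution on $W_j$, with $|z|_j$ small.*

1. *We have $(i\partial_t+\Delta+\mathcal P)z+|z|^2z=F$ with $\|F\|_{Y_0'(W_j)}\lesssim|z|_j^2+d_j$. The jump of $z^\flat$ at $t_{j+1}$ belongs to $\mathcal N+i\mathcal N$. This jump and $\theta_{j+1}-\theta_j$ are also $O(|z|_j^2+d_j)$.*
2. *Let $k^{-1/2}\le c_1\le1$ and $0<A_j\le1$, and assume that*
$$[z-\widetilde R]_j+|z|_j^{4/3}+d_j^{1/3}\le c_1A_j.\tag{3.10}$$
*Then*
$$\Gamma_j^+=A_j^2\,T_j\big(\alpha_j+O(c_1)\big),\qquad\mathfrak m_j^+=A_j^3\big(\operatorname{Re}(e^{-i\theta_j}\zeta_j)+O(c_1)\big),$$
*where $T_j$ is an invertible matrix depending only on $s_{j+1}-s_j$.*

**Proof.** Write $Y=|z|_j$, $d=d_j$, $A=A_j$ and $q(\varepsilon)=Q(2|\varepsilon|^2+\varepsilon^2)$. By (2.4) and the definition of $\rho$,
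$$\varepsilon_s=\mathcal L\varepsilon+i\big(U\varepsilon+q(\varepsilon)+|\varepsilon|^2\varepsilon+E\big),\tag{3.11}$$
where $|U|\lesssim d^{1/2}\langle y\rangle^2$ and $|E|\lesssim e^{-|y|/2}\big(d+d^{1/2}(|\varepsilon|+|\varepsilon|^2)\big)$. By (3.9) and (2.1), $\Pi\varepsilon=O(Y^2+d)$ on $W_j$. This gives 1.

We prove 2. Put $\eta=c_1A$. By (3.10),
$$Y^3+d^{1/2}Y+d\lesssim\eta^2,\qquad Y^4+d^{1/2}Y^2+d\lesssim\eta^3.\tag{3.12}$$

**Step 1.** We remove the changes of phase and of profile. At $s_{j+1}$, with $\theta'=\theta_{j+1}-\theta_j=O(Y^2+d)$,
$$\varepsilon'=e^{-i\theta'}\varepsilon-i\theta'Q+O(\eta^3),$$
and the error lies in $\mathcal N+i\mathcal N$. Both $\Gamma$ and $N(\cdot,\varepsilon)$ vanish on $iQ$. A rotation by $\theta'$ changes $\Gamma(\varepsilon)$ by $O(\theta'Y)$ and $N(\varepsilon,\varepsilon)$ by $O(\theta'Y^2)$. Using the second formula for $\mathfrak m_j$, we get
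$$\Gamma_j^+=\Gamma(\varepsilon(s_{j+1}))+O(\eta^2),\qquad\mathfrak m_j^+=\mathfrak m_j(\varepsilon(s_{j+1}))+O(\eta^3).$$

**Step 2.** We decompose $\varepsilon$. Let $R=R^{\alpha_j,\zeta_j}(s-s_j,\cdot)$. By (3.10),
$$\varepsilon=\varepsilon_0+c,\qquad\varepsilon_0=e^{-i\theta_j}AR+g.$$
Here $\|\chi g\|_{L^2H^{1/2}}+\|\chi^2g\|_{L^\infty L^2\cap L^4L^4}\lesssim\eta$, and $c$ is a constant seen in the frame. Its modulus does not depend on $y$ and is comparable to a number $\gamma$ with $\varpi_j\gamma\lesssim\eta$.

The number $\gamma$ may be much larger than $A$, so we must use the oscillation of $c$. We have $\|\chi\varepsilon_0\|_{L^2H^{1/2}}\lesssim k^{1/2}A$, and
$$\Big|\int f_1f_2e^{i\kappa y_1}\Big|\lesssim|\kappa|^{-1/2}\big(\|f_1\|_{H^{1/2}}\|f_2\|_{L^2}+\|f_1\|_{L^2}\|f_2\|_{H^{1/2}}\big).$$
Call a monomial in $\varepsilon_0,c$ and their conjugates *unbalanced* if its degrees in $c$ and $\overline c$ differ. If it has degree $l\le3$, its integral over the window against a Schwartz function is
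$$O\big(\varpi_j^3\gamma(\gamma+A)^{l-1}\big)=O(\eta A^{l-1}).\tag{3.13}$$
By Lemma 2.1, uniformly in $s$ and in any polynomially weighted $H^1$ norm,
$$Bc=O(\varpi_j^3\gamma),\qquad B\varepsilon_0=O(k^{-1/2}A+\eta)=O(\eta).\tag{3.14}$$
In particular, $B\varepsilon_0$ may replace one factor $\varepsilon_0$ in (3.13).

**Step 3.** We compute $\Gamma$. By (3.9) and (3.14), $(\varepsilon,Q)=O(\eta^2)$ at $s_j$. The seven quantities $(\varepsilon,Q)$ and $\Gamma(\varepsilon)$ form a closed subsystem of (2.1), and they vanish on $iQ$. So a real multiple of $Q$ in the bracket of (3.11) has no effect on them. This removes the term $2|c|^2Q$.

The other terms of $q(\varepsilon)$ containing $c$ are unbalanced. The terms of $q(\varepsilon_0)$ containing $g$ are $O(\eta A)$, and those which oscillate at frequency $k$ contribute $O(A^2/k)$. By (3.12), up to $O(\eta A)$ and to multiples of $iQ$, the forcing is therefore
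$$4iA^2\vartheta^2\operatorname{Re}\big(\pi_1e^{i\nu_2\cdot y}+\pi_2e^{i\nu_1\cdot y}\big)Q.$$
Let $A^2T_j\alpha$ be the value of $\Gamma$ which this forcing produces at $s_{j+1}$. By (2.1) and (3.4), the first two components of $T_j\alpha$ determine the integrals of $\operatorname{Re}\pi_1$ against $\vartheta^2$ and $s\vartheta^2$. The last four determine those of $\operatorname{Im}\pi_1$ and $\operatorname{Im}\pi_2$. These six numbers determine $\alpha$. So $T_j$ is invertible, with uniformly bounded inverse.

**Step 4.** We compute $\mathfrak m_j$. The mass of $Q_j+\varepsilon$ is conserved, and $(\varepsilon,iU\varepsilon+i|\varepsilon|^2\varepsilon)=0$. So Lemma 2.1 gives
$$\frac d{ds}\mathfrak m_j(\varepsilon)=-2N\big(\varepsilon,iq(\varepsilon)+iE\big)+2\big(B\varepsilon,iU\varepsilon+i|\varepsilon|^2\varepsilon\big).$$
This holds for Schwartz data, and in integrated form for $L^2$ data by approximation. By (3.12), only the term with $q$ matters. Since $N(\varepsilon,iQ)=0$,
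$$N(\varepsilon,iq(\varepsilon))=\operatorname{Im}\int Q\,(|\varepsilon|^2-2|c|^2)\,\varepsilon-\big(B\varepsilon,i(q(\varepsilon)-2|c|^2Q)\big).$$
The last term integrates to $O(\eta A^2)$, by (3.13) and (3.14). In the first one, every monomial containing $c$ is unbalanced. Hence
$$\mathfrak m_j(\varepsilon(s_{j+1}))=-2A^3\operatorname{Im}\Big(e^{-i\theta_j}\iint Q|R|^2R\Big)+O(\eta A^2).$$
We have $\nu_3=\nu_1+\nu_2$ and $|\nu_3|^2=|\nu_1|^2+|\nu_2|^2$. The only term of $|R|^2R$ which does not oscillate in $y$ at frequency $k$ is therefore $2R_1R_2\overline{R_3}$. We conclude by (3.5). ∎

## 4. Mass concentration

**Proof of Theorem 1.2.** We proceed in four steps.

**Step 1.** Choice of the constants and of the path.

Fix $c_1$ so small that the errors $O(c_1)$ in Lemma 3.3 are less than $\min(\alpha_0,1)$. Next choose $k$ large, then $m_0$ small depending on $k$. Given $m\le m_0$, let $\delta$ be small depending on $k$, $m$ and $\eta$, and put $\delta_n=\delta(4C_0)^{-n}$. We allow all pulse parameters such that
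$$A_j\ge0,\qquad\sum_{W_j\subset J_n}A_j^2\le\delta_n^2,\qquad|\alpha_j|\le\alpha_0,\qquad|\zeta_j|\le1.\tag{4.1}$$

Let $r^{(n)}$ be the sum of the pulses of $J_n$, with $r^{(0)}=0$. By Lemma 3.2(2), $|||r^{(1)}+\dots+r^{(n-2)}|||\le C_k\delta$ for $T=n$. So Lemma 3.1 defines, on $(-\infty,-n]$,
$$g_n=g[r^{(1)}+\dots+r^{(n-2)}],\qquad w_n=e^{i\omega t}\varphi+r^{(1)}+\dots+r^{(n-2)}+g_n.$$
The function $w_n$ solves (3.1) and has mass at most $2m$. By (1.4), $\|w_n\|_{BV^{4/3}(J_n)}\lesssim m^{1/2}$.

We choose $(\beta_n,\tau_n)$ by induction, with $\tau_n$ decreasing. We take $\ell=\tau_n^{10}$ at all the endpoints of the legs of $J_n$, except at $-n-1$, where $\ell=\tau_{n+1}^{10}$. We normalize $s$ and $\Phi$ at $t=-1$.

Once the first $n-1$ pairs are chosen, the path is known on $J_1,\dots,J_{n-2}$. As the finitely many parameters of these stages vary in (4.1), $w_n$ describes a compact subset $\mathcal K_n$ of $C(J_n;L^2)$. We take $\beta_n$ large, and then $\tau_n$ small, so that:

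- the results of Sections 2 and 3 apply, and $(n+1)^4(\beta_n\tau_n)^2\le\delta^2$;
- $\big(\sum_{W_j\subset J_n}d_j^{2/3}\big)^{1/2}\le\delta_n^6$, which is possible by (2.5);
- the quantity $o(1)$ of Proposition 2.6, for the set $\mathcal K_n$, is at most $\delta_n^6$.

These conditions are uniform in the numbers $\ell$, so they are not affected by the later choice of $\tau_{n+1}$. By Lemmas 3.1 and 3.2,
$$\|(g_{n+1}-g_n)(-n-1)\|_{L^2}\le C_{m,k}\,\delta^2\delta_{n-1}.\tag{4.2}$$

**Step 2.** Controlled solutions.

Fix $n_0$. Take parameters satisfying (4.1), with $A_j=0$ in the stages $n>n_0$. Let $u$ be the controlled solution which starts, at the left endpoint of $J_{n_0+2}$, from the reset of $Q+w_{n_0+2}^\flat$. On $J_n$ we write
$$z=w_n+r^{[n]}+h_n,\qquad r^{[n]}=\sum_{l\ge n-1}r^{(l)}.$$
We claim that $u$ exists up to $t=-1$ and that
$$\|h_n\|_{S\cap X(J_n)}\le\tfrac12c_1\delta_n,\tag{4.3}$$
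where the value of $h_n$ after the last reset of $J_n$ is included.

Initially, $\|h_{n_0+2}\|_{L^2}\lesssim\max_j|w_{n_0+2}|_j\le\delta_{n_0+2}^6$. At $t=-n-1$ we have $h_n=h_{n+1}+g_{n+1}-g_n$. So, by (4.2) and descending induction on $n$,
$$\|h_n(-n-1)\|_{L^2}\le\tfrac12c_1\delta_{n+1}+C_{m,k}\delta^2\delta_{n-1}.\tag{4.4}$$

Assume that (4.3) holds up to the beginning of a window $W_j\subset J_n$. Then $\|z(t_j)\|_{L^2}\lesssim m^{1/2}$. The window has length $\approx\lambda_j^2$, and the soliton has size $O(\lambda_j^{-1})$. So Strichartz's estimates and (3.11) show that $u$ exists on $W_j$, with $\|z\|_{S(W_j)}\lesssim m^{1/2}$. Up to the end of $W_j$ we thus have, in $J_n$,
$$\|z\|_S^2+\sum_{l\le j}|z|_l^2\lesssim m.$$
By Lemma 3.3(1), $\theta$ is admissible, and between the resets
$$(i\partial_t+\Delta+\mathcal P)h_n=(V-\mathcal P)w_n-\mathcal Pr^{[n]}-\big(|z|^2z-|w_n|^2w_n\big)+F.$$
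If $\psi_l$ is the jump of $z^\flat$ at the end of $W_l$, add $\big(\frac{s-s_l}{s_{l+1}-s_l}\psi_l\big)^\sharp$ to $h_n$ on $W_l$. This makes $h_n$ continuous. It changes $h_n$ in $S\cap X$, and $F$ in $Y_0'$, by at most a constant times the $\ell^2$ norm of the jumps.

We estimate the four sources.

- The response to $(V-\mathcal P)w_n$ is at most $\delta_n^6$, by Step 1.
- By Lemma 3.2(1), $\|\mathcal Pr^{[n]}\|_{X'}\lesssim k^{-1/6}\delta_{n-1}$.
- The cubic term has norm $\lesssim m(C_k\delta_{n-1}+\|h_n\|_S)$ in $L^{4/3}L^{4/3}$.
- The source $F$ and the jumps are controlled by the $\ell^2$ norm of $|z|_l^2+d_l$. Since $\max|w_n|_l\le\delta_n^6$ and $\sum|r^{[n]}|_l^2\lesssim\delta_{n-1}^2$, this norm is $\lesssim\delta_{n-1}^2+m^{1/2}\|h_n\|_X$.

Proposition 2.5, with the sources extended by zero after $W_j$, gives
$$\|h_n\|_{S\cap X}\le C_0\|h_n(-n-1)\|_{L^2}+C\big(k^{-1/6}+C_km+\delta\big)\delta_{n-1}+Cm^{1/2}\|h_n\|_{S\cap X}.$$
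Now $C_0\delta_{n+1}=\delta_n/4$ and $\delta_{n-1}=4C_0\delta_n$. By (4.4) and the order in which $k,m,\delta$ were chosen, (4.3) holds up to the end of $W_j$. This proves the claim.

There are finitely many windows. So $u$, the phases, the defects and the norms used above depend continuously on the parameters.

**Step 3.** Choice of the pulses.

For the windows of $J_1,\dots,J_{n_0}$, define
$$A_j^*=c_1^{-1}\big([z-\widetilde R]_j+|z|_j^{4/3}+d_j^{1/3}\big)>0.$$
On $J_n$ we have $z-\widetilde R=w_n+(r^{[n]}-\widetilde R)+h_n$. By Step 1, Lemma 3.2(1) and (4.3),
$$\Big(\sum_{W_j\subset J_n}A_j^{*2}\Big)^{1/2}\le\tfrac12\delta_n+Cc_1^{-1}\big(k^{-1/6}\delta_{n-1}+\delta_{n-1}^{4/3}\big)\le\delta_n.$$
Let $\alpha_j^*$ and $\zeta_j^*$ be the projections, onto the balls $|\alpha|\le\alpha_0$ and $|\zeta|\le1$, of
$$\alpha_j-(A_j^*)^{-2}T_j^{-1}\Gamma_j^+\qquad\text{and}\qquad e^{i\theta_j}\big(\operatorname{Re}(e^{-i\theta_j}\zeta_j)-(A_j^*)^{-3}\mathfrak m_j^+\big).\tag{4.5}$$
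This defines a continuous map of the compact convex set (4.1) into itself. By Brouwer's theorem it has a fixed point.

At the fixed point $A_j=A_j^*$, so (3.10) holds. By Lemma 3.3(2) and the choice of $c_1$, both quantities in (4.5) lie inside their balls. Hence they equal $\alpha_j$ and $\zeta_j$, which means that $\Gamma_j^+=0$ and $\mathfrak m_j^+=0$.

We have obtained a true solution $u^{n_0}$ of (1.1) on $[-n_0-1,-1]$. Write the sum of its pulses as $e^{it\Delta}u_-^{n_0}$. Then $\|u_-^{n_0}\|_{L^2}\le C_k\delta\le\eta$. On each $W_j\subset J_n$ with $n\le n_0$,
$$\big\|u^{n_0}-(e^{i\theta_j}Q_j)^\sharp-e^{i\omega t}\varphi-e^{it\Delta}u_-^{n_0}\big\|_{L^2}=\|g_n+h_n\|_{L^2}\le\frac{C_{m,k}\,\delta}{|t|}.\tag{4.6}$$

**Step 4.** Conclusion.

The path does not depend on $n_0$. On each compact time interval, $u^{n_0}$ is bounded in $L^\infty L^2\cap L^4L^4$. By local smoothing it is bounded in $L^2H^{1/2}_{\rm loc}$, and by the equation it is equicontinuous in $H^{-2}$.

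A subsequence therefore converges weakly in $L^2$ at each time and strongly in $L^2_{\rm loc}(dt\,dx)$, and its cubic term converges weakly in $L^{4/3}$. The limit $u$ satisfies Duhamel's formula, so it is a solution of (1.1) on $(-\infty,-1]$.

We may also assume that $u_-^{n_0}\rightharpoonup u_-$ and that each $e^{i\theta_j}$ converges. Then (4.6) passes to the limit by weak lower semicontinuity. Since $\lambda$, $b$ and $\mu_j$ tend to $0$ as $t\to-\infty$, the theorem follows. ∎

**Proof of Theorem 1.1.** Apply (1.2) to the solution of Theorem 1.2. We obtain a solution $v$ on $[-1,0)$. The transformation preserves the $L^2$ norm and sends $e^{it\Delta}u_-$ to a free wave $e^{it\Delta}u^*$. Hence, as $t\nearrow0$,
$$v(t)=v_1(t)+v_2(t)+u^*+o_{L^2}(1),$$
where, with $\lambda$ and $p$ evaluated at $1/t$,
$$|v_1|=\frac1{|t|\lambda}Q\Big(\frac{x-tpe_1}{t\lambda}\Big),\qquad|v_2|=\frac1{|t|}\Big|\varphi\Big(\frac xt\Big)\Big|.$$
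These functions have masses $M$ and $m$. They are asymptotically orthogonal, because $\lambda\to0$. Their mass outside $B(0,|t|^{1/2})$ tends to zero, and so does the mass of $u^*$ inside this ball. The stated limits follow. In particular, $v$ has no limit in $L^2$, so it blows up at $t=0$. We take $u(t)=v(t-1)$. ∎

## 5. Further results

By a solitary wave profile we mean a nonzero solution $R\in H^1(\mathbb R^2;\mathbb C)$ of $\Delta R-R+|R|^2R=0$.

**Corollary 5.1.** *Let $m$ and $\eta$ be small. Then the mass concentrated in Theorem 1.1 is not a sum of masses of solitary wave profiles. Moreover, the solution of Theorem 1.2 cannot be written, up to $o_{L^2}(1)$ along any sequence $t_n\to-\infty$, as an asymptotically orthogonal sum of a fixed free wave and of solitary wave profiles transformed by symmetries of (1.1).*

**Proof.** By Pohozaev's identities, a profile satisfies $\|\nabla R\|_{L^2}^2=\|R\|_{L^2}^2=\frac12\|R\|_{L^4}^4$. So its mass is at least $M$, by the sharp Gagliardo–Nirenberg inequality.

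A sequence of profiles whose masses tend to $M$ is optimizing for that inequality. It therefore converges to $Q$ in $H^1$, up to translations and phases. The kernel of $\mathcal L$ is spanned by $iQ$ and $\nabla Q$, so the sequence is eventually equal to $Q$ up to these symmetries. Hence, for some $m_1\in(0,M)$, no profile has mass in $(M,M+m_1)$. This proves the first assertion for $m<m_1$.

If $m+\eta^2<m_1$, a decomposition as in the statement contains at most one profile, of mass $M$. A free wave tends to zero in $L^2_{\rm loc}$. So the mass of $u(t_n)$ in any fixed ball would be at most $M+o(1)$. By Theorem 1.2, it exceeds $M+m/2$ in a large ball for all large $n$, a contradiction. ∎

For a different, saturated nonlinearity, Soffer [25] recently constructed solutions which neither scatter nor stay localized. They have exactly the mass $M$ and converge to $Q$ after rescaling along a sequence of times.

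**Remark 5.2.** The solution $v$ above also has a blow-up profile which is not a solitary wave. Indeed, $|t|e^{i\omega/t}v(t,tx)\rightharpoonup\varphi(x)$ weakly in $L^2$ as $t\nearrow0$, and the mass of $\varphi$ is as small as we wish.

**Remark 5.3.** We claim no regularity of the data beyond $L^2$. By (1.3), the data of Theorem 1.1 are not in $H^1$ when $m$ and $\eta$ are small. Quantization for $H^1$ solutions of large mass remains open. The mechanism does not apply in dimension $d\ge3$, where the potential created by a soliton of size $\lambda$ has integral of order $\lambda^{d-2}$.
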